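\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathabx,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Wh}{Wh}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\oW}{\overline{W}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
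\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\tHM}{\widehat{\mathit{HM}}}
\newcommand{\fHM}{\widecheck{\mathit{HM}}}
\newcommand{\spinc}{$spin^c$\ }
\newcommand{\Step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Monopoles and holomorphic triangles]{Monopoles and Holomorphic Triangles:\\ An Isomorphism of Functors on Rational Homology Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{1}

\begin{abstract}
Heegaard Floer homology and monopole Floer homology are known to assign isomorphic groups to each closed 3-manifold. We prove that, with $\F_2$ coefficients, they are isomorphic as functors on the category of \spinc rational homology 3-spheres and \spinc cobordisms with $b_1=0$. No condition is placed on the intersection forms of the cobordisms.

As applications, we identify the relative invariants of 4-manifolds with $b_1=0$ and rational homology sphere boundary, and the mapping class group actions, in the two theories. The proof glues Whitehead link exteriors along tori, so that cobordism maps become the action of first homology on the Floer group of a single 3-manifold.
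\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

\subsection{An Overview}
The Heegaard Floer theory of Ozsv\'ath--Szab\'o \cite{OS04a,OS06} and the monopole Floer theory of Kronheimer--Mrowka \cite{KM} both attach modules to closed 3-manifolds and homomorphisms to cobordisms. The modules are isomorphic, by Kutluhan--Lee--Taubes \cite{KLT}, or by Colin--Ghiggini--Honda \cite{CGH} together with Taubes \cite{Ta}. Both proofs pass through embedded contact homology. They depend on auxiliary geometry on the 3-manifold which need not extend over a cobordism, and they do not compare the homomorphisms. That comparison is a well-known problem; see \cite[Section 1.5]{Ze}, and \cite{Ii} for a recent situation in which it is needed.

Our starting point is Wang's work \cite{Wa} on monopoles for 3-manifolds with toroidal boundary. One of his aims is a (3+1)-dimensional field theory parallel to the one on the Heegaard Floer side, and he shows that gluing along tori is compatible with cobordism maps. His comparisons with other Floer theories, however, concern the groups only. The goal of this paper is to compare the field theories themselves, in the basic case of rational homology spheres.

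\subsection{Summary of Results}
We work over $\F=\F_2$. Let $\mathbf{Q}$ be the category whose objects $(Y,\ft)$ are oriented rational homology 3-spheres with a \spinc structure, and whose morphisms $(W,\s)$ are smooth connected oriented \spinc cobordisms with $b_1(W)=0$, up to diffeomorphism relative to the boundary. We normalize the absolute gradings so that $\HF^-(S^3)$ and $\tHM_*(S^3)$ are generated in degree $0$.

\begin{theorem}\label{T1.1}
There are isomorphisms of absolutely graded $\F[U]$-modules
\[
\Psi_{Y,\ft}:\HF^-(Y,\ft)\to\tHM_*(Y,\ft),
\]
one for each object of $\mathbf{Q}$, such that
\[
\Psi_{Y_1,\ft_1}\circ\HF^-(W,\s)=\tHM_*(W,\s)\circ\Psi_{Y_0,\ft_0}
\]
for every morphism $(W,\s):(Y_0,\ft_0)\to(Y_1,\ft_1)$. The functors $\HF^+$ and $\fHM_*$ on $\mathbf{Q}$ are isomorphic as well.
\end{theorem}

Cobordisms out of $S^3$ and mapping cylinders are morphisms of $\mathbf{Q}$, so the following is immediate.

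\begin{corollary}
Let $Y$ be a rational homology sphere.
\begin{enumerate}
\item A single isomorphism $\Psi_Y$ takes the Ozsv\'ath--Szab\'o relative invariant of $(X,\s)$ to its Seiberg--Witten relative invariant, for all compact connected \spinc 4-manifolds with $\partial X=Y$ and $b_1(X)=0$.
\item The graded modules $\HF^-(Y)$ and $\tHM_*(Y)$ are isomorphic representations of $\pi_0\mathrm{Diff}^+(Y)$, and so are the two reduced Floer groups.
\item An $\F[U]$-linear relation among the maps induced by morphisms of $\mathbf{Q}$ holds in one theory if and only if it holds in the other.
\end{enumerate}
\end{corollary}

\begin{remark}
The theorem has limitations. It does not cover $b_1>0$ or integer coefficients. The isomorphism comes from a compactness argument, and we do not claim that it is unique or that it equals the map of \cite{KLT}. The two flavors are treated separately, with no claim about the long exact sequence relating them.
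\end{remark}

\subsection{A Remark on the Proof}
We use the theorem of Kutluhan--Lee--Taubes as a black box. The feature that matters is that it respects the action of $H_1$. If a solid torus in $Y$ is replaced by a suitable Dehn filling of a Whitehead link exterior, then a product of classes in $H_1$ of the new manifold acts like a 2-handle cobordism map. In this way the whole cube of maps attached to a framed link is encoded in the Floer homology of one auxiliary 3-manifold, and the two cubes are isomorphic (Theorem \ref{T5.1}).

A cube does not know when two of its vertices are diffeomorphic. We recover this information by realizing each Kirby move as a zigzag of surjective edges in a larger cube. Two numbers, the $b^+$ and the Dirac index of a filling, obstruct this procedure. They are removed by a calculation with sums of trefoils.

\subsection{Relations with Earlier Work}
The comparison of the 4-dimensional theories was first proposed, for closed 4-manifolds, in \cite[Conjecture 1.2]{OS06}. Beyond the groups, it is known that the absolute gradings agree \cite{CG,HR,Ra}, as do the sutured theories and their contact classes \cite{Le,BS}. Wuebben \cite{Wu} has recently proved naturality for a different comparison, the Atiyah--Floer isomorphism.

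No theorem of \cite{Wa} is used here, but we take two ideas from it: to vary the manifold glued along a torus while carrying along the cobordisms supported elsewhere, and to eliminate reducibles by a connected summand. The lemmas of Section \ref{Sec2} are variants of familiar facts. In particular, for the relation between surgery on loops and the $H_1$-action, see \cite[Proposition 7.2]{DLVW} and the work of Zemke cited there. The Hopf link moves of Section \ref{Sec6} are a diagrammatic form of Wall's diffeomorphisms \cite{Wall}.

\subsection{Organization}
Section \ref{Sec2} lists the properties of the two theories that we need. Sections \ref{Sec3} and \ref{Sec4} compare images of cobordism maps, and Section \ref{Sec5} compares cubes. Section \ref{Sec6} deals with Kirby moves. Theorem \ref{T1.1} is proved in Section \ref{Sec7}.

\part{From Groups to Cubes}

In this part we promote the isomorphism of Floer groups to an isomorphism of cubes of 2-handle maps. The auxiliary 3-manifolds have large first Betti numbers, so we make no assumption on $b_1$.

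\section{The Two Theories}\label{Sec2}

\subsection{Review}
All 3-manifolds are closed, connected and oriented, and all cobordisms are connected. Put
\[
R=\F[[U]],\qquad \A(Y)=R\otimes\Lambda^*(H_1(Y)/\mathrm{Tors}).
\]
Let $F$ be the $U$-completion of $\HF^-$ and let $G=\tHM_\bullet$. The letter $E$ stands for either $F$ or $G$.

For a framed link $L\subset Y$, let $W(L):Y\to Y_L$ be the trace of surgery, and let $\oW(L):Y_L\to Y$ be the same manifold with the opposite orientation. Thus $\oW(L)$ is the trace of the dual link. We write $L+\bn$ for $L$ with its framings shifted by the vector $\bn$; an integer stands for a constant vector. For a framed knot $K$, let $V(K):Y_K\to Y_{K+1}$ be the trace of a $(-1)$-framed meridian. Then
\begin{equation}\label{E2.1}
V(K)\circ W(K)=W(K+1)\#\CPb,\qquad \oW(K+1)\circ V(K)=\oW(K)\#\CPb .
\end{equation}

Both theories have the following properties.
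\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $E(Y)$ is finitely generated over $R$. It is the direct sum of $\A(Y)$-modules $E(Y,\ft)$, relatively graded modulo the divisibility of $c_1(\ft)$. A \spinc cobordism induces a homogeneous $R$-linear map $E_{W,\s}$, which intertwines the actions of classes on the two ends that are rationally homologous in $W$. Products induce the identity. For each $N$, all but finitely many $E_{W,\s}$ have image in $U^NE$, so the \emph{total map} $E_W=\sum_\s E_{W,\s}$ is defined. Finally,
\[
E_{W_2,\s_2}E_{W_1,\s_1}=\sum_{\s|W_i=\s_i}E_{W_2\circ W_1,\s}.
\]
\item\label{A2} Blowing up, with Chern number $e$ on the exceptional sphere, multiplies $E_{W,\s}$ by $U^{(e^2-1)/8}$.
\item\label{A3} The total maps of $W(K)$, $V(K)$ and $\oW(K+1)$ form an exact triangle.
\item\label{A4} Let $h:E(Y)\to E(Y\#S^1\times S^2)$ be the 1-handle map, $h^\dagger$ the 3-handle map in the other direction, and $x=[S^1\times\mathrm{pt}]$. Then $h^\dagger xh=\Id$.
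\end{enumerate}

For $F$, see \cite[Section 3]{OS06} and \cite[Theorems A--C, Corollary F]{Ze}. Property \ref{A3} is dual to the exact triangle for $\HF^+$ in \cite[Section 4]{OS05}, and \ref{A4} holds by the definition of the handle maps. For $G$, see \cite[Sections 3 and 23, Theorem 39.3.1]{KM} and \cite[Theorem 2.4]{KMOS}. Property \ref{A4} for $G$ is an instance of the gluing argument that proves the blow-up formula \cite[Section 39.3]{KM}; see also \cite{Lin}. That argument shows that the map of $([0,1]\times Y)\#X$, with a class from $X$ inserted, depends on $X$ only through the relative invariant of $X\setminus B^4$ in $\tHM_\bullet(S^3)$. For $X=S^1\times S^3$ with positive scalar curvature, the moduli space is a circle of reducibles, which $x$ cuts down to a point. So the relative invariant is $1$, as it is for $S^4$.

A \emph{matching} for $(Y,\ft)$ is an $\A(Y)$-linear isomorphism $F(Y,\ft)\to G(Y,\ft)$ preserving the relative grading. Our main input is the following.

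\begin{enumerate}[resume,label=(A\arabic*)]
\item\label{A5} Every $(Y,\ft)$ has a matching. If $Y$ is a rational homology sphere, matchings preserve the absolute grading.
\end{enumerate}

The first sentence is \cite[V, Theorem 1.4]{KLT}, combined with \cite[Theorem 31.1.1]{KM} when $\ft$ is not torsion. That theorem is stated over $\Z$ and we use it, as is customary, over $\F$. Its proof consists of isomorphisms and homotopy equivalences of free chain complexes, compatible with the module structures up to homotopy, and these survive reduction modulo 2. The second sentence follows from \cite{CG,HR,Ra}.

By \ref{A5}, the following facts from \cite{OS04a} hold in both theories. The module $E(Y,\ft)$ is finite if $\ft$ is not torsion. It vanishes if $|\langle c_1(\ft),\Sigma\rangle|>2g-2$ for a surface $\Sigma\subset Y$ of genus $g\geq1$. As an abstract $R$-module, it is unchanged by connected sum with a lens space and is doubled by connected sum with $S^1\times S^2$. We will also use that a surjection between isomorphic finitely generated $R$-modules is an isomorphism.

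\subsection{Images}
Put
\[
I(W)=\sum_\s\im E_{W,\s},\qquad I(L)=I(\oW(L))\subset E(Y).
\]
A subscript $\ft$ denotes the component in $E(Y,\ft)$. A link is \emph{torsion} if each component is rationally null-homologous.

A decomposition $W=W_2\circ W_1$ along $Y$ is \emph{rigid} if $H_2(Y)\to H_2(W,\partial W)$ vanishes, so that the sum in \ref{A1} has one term. This happens if $W_2=W(L)$ or $W_1=\oW(L)$ for a torsion link $L$. In particular, it happens if either piece is $W(L)$ or $\oW(L)$ for a torsion link with nonsingular linking matrix. Whenever we factor a map $E_{W,\s}$ without comment, one of these cases applies. By \ref{A1},
\begin{equation}\label{E2.2}
\sum_\s E_{W_2,\s}\big(I(W_1)\big)\subset I(W),\quad\text{with equality in the rigid case.}
\end{equation}

\subsection{Spheres and Surfaces}
Let $O$ be a $0$-framed unknot in a ball of $Y$.

\begin{lemma}\label{L2.1}
Let $p\geq1$.
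\begin{enumerate}
\item The cobordisms $W(O-p)$ and $\oW(O+p)$, with Chern number $e$ on the core sphere and $|e|\leq p$, induce isomorphisms between the corresponding \spinc summands.
\item If $W$ contains a sphere $S$ of square $-p$ with $|\langle c_1(\s),S\rangle|\geq3p/2$, then $E_{W,\s}=U^nf$ for an $R$-linear map $f$ and some $n\geq p/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{E2.1}, there is a cobordism $V$ such that $V\circ W(O-p)$ is a product blown up $p$ times. The core sphere is homologous to the sum of the exceptional spheres. Write $e$ as a sum of $p$ signs $\epsilon_i$, and let $\psi$ be the map of $V$ in the resulting \spinc structure. The Chern numbers $\epsilon_i+2j$ induce the same structure on $V$. If $\phi_{e'}$ is the map of $W(O-p)$ with Chern number $e'=e+2pj$, then \ref{A2} gives
\[
\psi\phi_{e'}=U^{(e'^2-e^2)/8p}.
\]
So $\psi$ is onto, and hence an isomorphism. This proves (1) for $W(O-p)$, and the other case is similar. For (2), a neighborhood of the incoming end, of $S$, and of an arc joining them is a copy of $W(O-p)$.
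\end{proof}

\begin{lemma}\label{L2.2}
If $W$ contains a surface $\Sigma$ of genus $g\geq1$ with $\Sigma^2\geq2g+2$, then $I(W)=0$.
\end{lemma}
\begin{proof}
Fix $\s$ and orient $\Sigma$ so that $\langle c_1(\s),\Sigma\rangle\geq0$. Blow up $\Sigma^2$ points of $\Sigma$. Extend $\s$ to $\tilde\s$ with Chern number $1$ on one exceptional sphere and $-1$ on the others. The proper transform $\tilde\Sigma$ has square zero and Chern number greater than $2g-2$. Cut along the connected sum of the incoming end with $S^1\times\tilde\Sigma$. The Floer group there vanishes, so the maps for the structures $\tilde\s+j\,PD[\tilde\Sigma]$, $j\in\Z$, add up to zero. For $j\neq0$, some exceptional sphere has Chern number other than $\pm1$. By \ref{A2}, $\im E_{W,\s}\subset UI(W)$. Now apply Nakayama's lemma.
\end{proof}

\begin{lemma}\label{L2.3}
The maps $h$ and $xh$ identify $E(Y_O)$ with $E(Y)\otimes\Lambda[x]$. The cobordism $W(O)$ induces $v\mapsto vx$, and the trace of a meridian of $O$, with any framing, induces the map that sets $x=0$. For any framed knot $K$, the map $E_{W(K)}E_{\oW(K)}$ is the action of the meridian $\mu$ of $K$ on $E(Y_K)$.
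\end{lemma}
\begin{proof}
Let $i=E_{W(O)}$ and let $\pi$ be the map of the meridian. Handle cancellation gives $\pi h=h^\dagger i=\Id$. The cobordism giving $\pi i$ has an $S^2$-bundle over $S^2$ as a summand, so $\pi i=0$ by Lemma \ref{L2.2}. Hence $(\pi,h^\dagger):E(Y_O)\to E(Y)^2$ is onto, and so is an isomorphism. Since $\pi x=0$ and $h^\dagger xh=\Id$, we get $i=xh$.

The cobordism $W(K)\circ\oW(K)$ is the trace of $\mu\subset Y_K$ and a $0$-framed meridian of $\mu$. Attach the latter first. The other handle then cancels the new $S^1\times S^2$ and makes $x$ homologous to $\pm\mu$. Its map $\pi'$ therefore satisfies $\pi'xh=\mu\pi'h=\mu$.
\end{proof}

\subsection{Large Framings}
Let $L\subset Y$ be a torsion link, and trivialize $\det\ft$ over $L$. An extension of $\ft$ over $W(L-p)$ or $\oW(L+p)$ is determined by its Chern numbers on the core disks. A family of extensions $\fr_p$, indexed by even $p$, is \emph{steady} if these numbers do not depend on $p$.

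\begin{lemma}\label{L2.4}
Let $L\subset Y$ be a torsion link.
\begin{enumerate}
\item There are vectors $\bn$, with all entries as large as we like, such that in both theories $E_{W(L-\bn)}$ is injective and $E_{\oW(L+\bn)}$ is surjective.
\item Suppose that $\ft$ is not torsion and that $\fr_p$ is steady. For large $p$, the map $E_{W(L-p),\fr_p}$ is injective on $E(Y,\ft)$, and $E_{\oW(L+p),\fr_p}$ maps onto $E(Y,\ft)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K$ be a knot of order $d$ in homology. Cap off a rational Seifert surface with the Seifert surface of a torus link in the 2-handle. This gives surfaces in $W(K+n)$ and $\oW(K-n)$ with
\[
\Sigma^2=d^2n+O(1),\qquad 2g=d(d-1)n+O(1).
\]
For large $n$ both cobordisms induce zero by Lemma \ref{L2.2}, and \ref{A3} gives (1) for $K$. For a link, treat the components in succession.

For (2), the module $E(Y,\ft)$ is finite, so finitely many \spinc structures on $W(L-\bn)$ have no common kernel on it. By \eqref{E2.1}, $W(L-p)$ sits in a blow-up of $W(L-\bn)$. If $p$ is large, each of these structures has an extension, with Chern numbers $\pm1$ on the exceptional spheres, that restricts to $\fr_p$. So each of their maps factors through $E_{W(L-p),\fr_p}$. The proof of surjectivity is the same.
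\end{proof}

\subsection{Sums of Trefoils}
This subsection concerns $F$ only. We use two further facts. First, $\CF^-(Y\#Y')\simeq\CF^-(Y)\otimes\CF^-(Y')$, and a cobordism supported in the second summand acts on the second factor; see \cite[Proposition 5.2]{HMZ} and \cite[Theorem C]{Ze}. We call this the K\"unneth formula. Second, for non-torsion $\ft$ the module $F(Y,\ft)\cong\HF^+(Y,\ft)$ is dual to $F(-Y,\ft)$, and turning a cobordism around transposes its map \cite[Theorem 3.5]{OS06}.

Let $T_m$ be the connected sum of $m$ right-handed trefoils. Let $\phi_e\in F(S^3_n(T_m))$ be the image of $1\in F(S^3)$ under the trace with Chern number $e$.

\begin{lemma}\label{L2.5}
\begin{enumerate}
\item For odd $n>2m$, the complex $\CF^-(S^3_n(T_m))$ in the spin structure has a free model generated in degrees at most $(n-1)/4-m$.
\item Fix $n\geq0$, $e$ and $N$. For large $m$ there is a chain map $\CF^-(S^3_n(T_m))\to R/U^N$ which sends $\phi_e$ to $1$ and every other $\phi_{e'}$ to $0$.
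\end{enumerate}
\end{lemma}
\begin{proof}
The knot complex of $T_m$ is the $m$-th tensor power of that of the trefoil, so its generators have Maslov grading equal to the Alexander grading minus $m$. Hence the large surgery complex $A_s$ is generated in degrees at most $s-m$. The large surgery formula \cite[Section 4]{OS04b} gives (1).

By the integer surgery formula \cite{OS08,MO}, the completed complex of $S^3_n(T_m)$ is the cone of a map $\prod A_s\to\prod B_s$ with $B_s\simeq R$, and the $\phi_e$ are the generators of the $B_s$. The two components of this map on $A_s$ have degrees $0$ and $-2s$, so they are divisible by $U^N$ when $m-|s|\geq2N$. For fixed $s$ and large $m$, the projection to $B_s/U^N$ is therefore a chain map.
\end{proof}

\begin{lemma}\label{L2.6}
Let $L\subset Y$ be a torsion link and let $\s$ be a \spinc structure on $W(L)$ whose restriction $\ft$ to $Y$ is not torsion. Let $L^m$ be obtained by tying $T_m$ into each component, keeping the framings and Chern numbers. For large $m$, the map $F_{W(L^m),\s}$ is injective on $F(Y,\ft)$.
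\end{lemma}
\begin{proof}
Choose $\bn$ by Lemma \ref{L2.4}(1). Let $L'$ be a push-off of $L$ along the framing $L-\bn$, carrying that framing. In $Y'=Y_{L'}$, the link $L^m$ is a split union of local copies of $T_m$ with framings $n_i$. Attaching the handles in the two possible orders gives
\[
F_{W(L')}F_{W(L^m),\s}(v)=\sum_\fr F_{W(L'),\fr}(v)\otimes\phi_{\mathbf{e}(\fr)}.
\]
Here $\fr$ runs over the extensions of $\ft$, and $\phi_{\mathbf{e}}$ is a tensor product of classes $\phi_e$. The function $\fr\mapsto\mathbf{e}(\fr)$ is injective and independent of $m$. The relevant summands of $F(Y')$ are finite. So they are killed by some $U^N$, and only finitely many $\fr$ contribute. For large $m$, Lemma \ref{L2.5}(2) recovers each $F_{W(L'),\fr}(v)$ from the sum, because $F(Y')/U^N$ injects into the homology of $\CF^-(Y')/U^N$. These elements determine $v$.
\end{proof}

\section{Whitehead Doubles}\label{Sec3}

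The goal of this section is to read the image of a cobordism from the module structure of a Floer group.

\subsection{The Construction}
Let $C\subset Y$ be a framed link. Take $m_i$ parallel copies of its $i$-th component and replace each copy by its Bing double, using the framing throughout. Write the result as $B\cup\kappa$, where $B$ and $\kappa$ each contain one component of every Bing double. Give all components the Seifert framing. Each of $B$ and $\kappa$ is an unlink, and all linking numbers vanish. Under the identification $Y_{\kappa+1}=Y$, the link $B$ becomes
\[
J=\Wh_\bfm(C),
\]
the union of the positively clasped Whitehead doubles of the parallel copies.

Let $X:Y'\to Y''$ be a trace between two surgeries on sublinks of $\kappa$, supported near $\kappa$. Its handles commute with those of $\oW(B+1)$, so \eqref{E2.2} gives
\begin{equation}\label{E3.1}
E_{X,\s}\big(I(B+1\subset Y')\big)\subset I(B+1\subset Y'').
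\end{equation}

\begin{lemma}\label{L3.1}
Let $\Gamma\in\A(Y_J)$ be the product of the meridians of $J$.
\begin{enumerate}
\item We have $I(J)=\im E_{\oW(J)}$. The map $E_{W(J)}$ is split injective over $R$, and it carries $I(J)$ onto $\Gamma E(Y_J)$.
\item $I(J+1)=I(J)$.
\item Let $\pi:E(Y_\kappa)\to E(Y)$ set the meridians of $\kappa$ equal to zero. Then
\[
I(C)\subset\pi\big(I(B+1\subset Y_\kappa)\big)\subset I(J).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The new classes in $H_2(Y_J)$ are represented by tori. So each \spinc structure on $Y$ has only one extension over $W(J)$ that contributes, which gives the first claim. Follow $W(J)$ by the cobordism $\oW(\kappa+1)$, with Chern numbers $1$, which undoes the surgery on $\kappa$. In the other order, this composite is a blown-up product followed by the trace of the unlink $B$. Its map is split injective by Lemma \ref{L2.3}, and hence so is $E_{W(J)}$. The same lemma gives $E_{W(J)}E_{\oW(J)}=\Gamma$.

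(2) Each component of $J$ remains a Whitehead double after surgery on the others. By (1) and \ref{A3}, the maps $E_V$ that raise the framings one at a time are onto. Now use \eqref{E2.1}, \eqref{E2.2} and \ref{A2}.

(3) The link $B\cup\kappa$ is an unlink in the boundaries of the 2-handles of $\oW(C)$. Its spanning disks give a decomposition $\oW(C)=\oW(B\cup\kappa)\circ X$. This is rigid, since the new second homology classes of $Y_{B\cup\kappa}$ can be pushed into those 2-handles. Hence $I(C)\subset\pi(I(B\subset Y_\kappa))$. Next, $I(B)\subset I(B+1)$ by \eqref{E2.1}. Finally, $\pi$ is also the map of the trace $Y_\kappa\to Y_{\kappa+1}$, so the last inclusion follows from \eqref{E3.1} and (2).
\end{proof}

\begin{lemma}\label{L3.2}
For the unknot $O$ in a ball of $Y$, we have $I(\Wh_{2n}(O-1))\subset U^nE(Y)$.
\end{lemma}
\begin{proof}
Put $m=2n$ and $J=\Wh_m(O-1)$. By Lemma \ref{L3.1}(1), the claim is equivalent to $\Gamma E(Y_J)\subset U^nE(Y_J)$. So by \ref{A5} it suffices to treat $F$.

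Draw $J$ as the Whitehead doubles of $m$ meridians of a $(+1)$-framed unknot $K$. By the symmetry of the Whitehead link, $(+1)$-surgery on $J$ turns $K$ into $T_m$. If $K$ is given the framing $r$, then $\oW(J+1)$ with Chern numbers $1$ is a cobordism
\[
X_r:S^3_r(T_m)\to S^3_r(K)
\]
of degree zero. By \eqref{E2.1}, $F_{\oW(J)}$ factors through the map of $X_1$. By the K\"unneth formula, it remains to show that the chain map of $X_1$ is homotopic to a multiple of $U^n$.

Take $r>2m$ odd. Raising the framing of $K$ from $1$ to $r$ gives a negative definite spin cobordism from $S^3$ to $S^3_r(K)$, a chain of $(-2)$-spheres. It induces an isomorphism on $\HF^\infty$ \cite[Section 9]{OS03}, and its degree is $(r-1)/4=d(S^3_r(K))$. So it induces a homotopy equivalence on $\CF^-$. Its composite with $X_1$ factors through $X_r$. The map of $X_r$ is divisible by $U^n$ by Lemma \ref{L2.5}(1).
\end{proof}

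\subsection{Realizing Images}

\begin{theorem}\label{T3.3}
Let $W:Y_0\to Y$ be the trace of a torsion link, and let $\ft$ be a non-torsion \spinc structure on $Y$. There are a framed link $C\subset Y$ and a double $J=\Wh_\bfm(C)$ such that, in both theories,
\[
I(W)_\ft=I(C)_\ft=I(J)_\ft .
\]
Consequently, the modules $I(W)_\ft$ of the two theories are isomorphic as relatively graded $\A(Y)$-modules.
\end{theorem}
\begin{proof}
The last sentence follows from the rest by Lemma \ref{L3.1}(1) and a matching for $Y_J$. In view of Lemma \ref{L3.1}(3) and the finiteness of $E(Y,\ft)$, two steps remain.

\Step{1} For any framed link $C$ and any $N$, there is $\bfm$ with
\[
I(\Wh_\bfm(C))\subset\im E_{\oW(C+2)}+U^NE(Y).
\]

Suppose first that $C$ is a knot. Let $C'$ be a push-off of a neighborhood of $C$ along the framing $C+1$, carrying that framing, and put $u=E_{W(C')}$. In $Y_{C'}$ the knot $C$ is a $(-1)$-framed unknot. Commuting the handles and applying Lemma \ref{L3.2}, we find
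\[
u\big(I(\Wh_{2n}(C))\big)\subset U^nE(Y_{C'}).
\]
By the Artin--Rees lemma, $I(\Wh_{2n}(C))\subset\ker u+U^NE(Y)$ for large $n$. By \ref{A3}, $\ker u=\im E_{\oW(C+2)}$.

For a link, replace the components of $C+2$ by doubles one at a time. At each stage, apply the case of a knot in the manifold obtained by surgery on all the other current components, and then apply the total map from that manifold to $Y$.

\Step{2} There is a framed link $C\subset Y$ with $I(C+2)\subset I(W)\subset I(C)$.

Write $W=W(K)$ and choose $\bn$ for $K\subset Y_0$ by Lemma \ref{L2.4}(1). Let $C$ be a push-off of $K$ along the framing $K+\bn+2$. Frame it so that it is isotopic in $Y_0$ to $K+\bn$. It is disjoint from $K$, so it also lies in $Y$. For $j=0,2$, reordering the handles gives
\begin{equation}\label{E3.2}
W\circ\oW(C+j\subset Y_0)=\oW(C+j\subset Y)\circ W\big(K\subset(Y_0)_{C+j}\big).
\end{equation}

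For $j=0$, the image of the left side is $I(W)$ by the choice of $\bn$. The linking matrix of $K\cup C$ is nonsingular when the entries of $\bn$ are large. So the right side is rigid, and its image lies in $I(C)$.

For $j=2$, the link $K$ is an unlink in $(Y_0)_{C+2}$ with framings $-n_i-2$. By Lemma \ref{L2.1}(1), the image of the right side contains $I(C+2)$. The left side is rigid, so its image lies in $I(W)$.
\end{proof}

\section{Matching Submodules}\label{Sec4}

Theorem \ref{T3.3} compares images as abstract modules. We now compare their positions in the Floer group, and then separate the \spinc structures.

\subsection{Several Images at Once}

\begin{proposition}\label{P4.1}
Let $W_1,\dots,W_r$ be traces of torsion links, all ending at $Y$, and let $\ft$ be non-torsion. There is a matching for $(Y,\ft)$ that preserves every $I(W_j)_\ft$.
\end{proposition}
\begin{proof}
We work in the summand $M=E(Y,\ft)$ and put $I_j=I(W_j)_\ft$. Choose disjoint links $C_j$ by Theorem \ref{T3.3}, with associated links $B_j$, $\kappa_j$ and $J_j$. Let $B$ and $\kappa$ be the unions. By Lemma \ref{L2.3},
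\[
E(Y_\kappa,\ft)=M\otimes\Lambda[x_1,\dots,x_n],
\]
where the $x_i$ are the meridians of $\kappa$. Let $\xi_j$ be the product of the meridians of $\kappa_j$, and let $\xi=\xi_1\cdots\xi_r$. Consider
\[
P=I(B+1\subset Y_\kappa)_\ft .
\]
By Theorem \ref{T3.3}, the modules $P$ of the two theories are isomorphic over $\A(Y_\kappa)$. It therefore suffices to prove
\begin{equation}\label{E4.1}
M\xi=\{y\in P: x_iy=0\text{ for all }i\},\qquad I_j\xi=\xi_jP\cap M\xi .
\end{equation}

In $Y$ the link $B+1$ is a $(+1)$-framed unlink, whose image is all of $M$. So \eqref{E3.1}, applied to $W(\kappa)$, gives $M\xi\subset P$. This proves the first identity.

In $Y_{\kappa_j}$, the components of $B\setminus B_j$ form a split unlink and can be discarded. Given $v\in I_j$, Lemma \ref{L3.1}(3) provides $y\in I(B+1\subset Y_{\kappa_j})$ with constant term $v$. By \eqref{E3.1}, $P$ contains $y\prod_{l\neq j}\xi_l$. Multiplying by $\xi_j$ gives $v\xi\in\xi_jP$.

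Conversely, let $\pi_j$ set the meridians of $\kappa_j$ equal to zero. By \eqref{E3.1}, \eqref{E2.2} and Lemma \ref{L3.1}(2), $\pi_j(P)$ lies in $I(J_j\subset Y_{\kappa\setminus\kappa_j})$. The unlink $\kappa\setminus\kappa_j$ is split from $J_j$, so all coefficients of elements of $\pi_j(P)$ lie in $I_j$. Since $\xi_jy=\pi_j(y)\xi_j$, this proves \eqref{E4.1}.
\end{proof}

\subsection{A Single $Spin^c$ Structure}
A \emph{decorated link} $\BM\subset S^3$ is an oriented framed link with an integer $c_K$ on each component, congruent to the framing modulo 2. Reversing $K$ and changing the sign of $c_K$ gives the same decoration. The $c_K$ are the Chern numbers of a \spinc structure on the trace. From now on, $Y_A$ denotes surgery on a sublink $A$, with its induced \spinc structure. An inclusion $A\subset A'$ gives a map
\[
E_{A,A'}:E(Y_A)\to E(Y_{A'}).
\]
Some components may be designated as \emph{null}. These must be $0$-framed and have zero linking number with all other components. A sublink is \emph{admissible} if its non-null part has nonsingular linking matrix. If $A$ is admissible, then $\BM\setminus A$ is a torsion link in $Y_A$.

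\begin{proposition}\label{P4.2}
Suppose that $\BM$ is admissible and that $c_K\neq0$ for some null component. There is a matching for $Y_\BM$ that preserves $\im E_{A,\BM}$ for every admissible $A$.
\end{proposition}
\begin{proof}
Write $(Z,\ft)=Y_\BM$; the structure $\ft$ is not torsion. The map $E_{A,\BM}$ is induced by $(\oW(\Lambda_A),\s_A)$, where $\Lambda_A$ consists of $0$-framed meridians of $\BM\setminus A$. Take these links disjoint for different $A$. Write $\Lambda_A=\Lambda_A^0\cup\Lambda_A^1$, where $\Lambda^0_A$ comes from the null components. Then $\Lambda_A^0$ is part of a basis of $H_1(Z)/\mathrm{Tors}$, and $\Lambda=\bigcup_A\Lambda_A^1$ is torsion.

Let $X=W(\Lambda-p):Z\to Z'$ with a steady \spinc structure $\fr$. For large even $p$, the map $u=E_{X,\fr}$ is injective by Lemma \ref{L2.4}(2).

\Step{1} If $p$ is large, any $\fr'\neq\fr$ with the same restriction to $Z'$ induces zero.

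We have $\fr'=\fr+\sum a_iPD[D_i]$, where the $D_i$ are the core disks and $a\neq0$. The restriction $\fr'|_Z$ differs from $\ft$ by a torsion class. Choose $\bn$ by Lemma \ref{L2.4}(1). Finitely many \spinc structures $\fv$ on $\oW(\Lambda+\bn)$ then have images that span all these summands of $E(Z)$. Their domains are finite and independent of $p$.

The cores in $X\circ\oW(\Lambda+\bn)$ form disjoint spheres $S_i$ of square $-p-n_i$. Since $\fr$ is steady,
\[
\langle c_1(\fr'\cup\fv),S_i\rangle=-2pa_i+O(1+|a|),
\]
uniformly in $p$. Take $i$ with $|a_i|$ maximal. Lemma \ref{L2.1}(2) shows that $E_{X,\fr'}$ kills the image of each $\fv$.

\Step{2} We record the remaining Chern numbers in lens space summands.

Place $\Lambda_A^1$ as a push-off of the corresponding part of $\Lambda$ along the framing $\Lambda-p$. In $Z'$ it becomes an unlink $O_A$ with framings $p$. Reordering the handles gives
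\[
X\circ\oW(\Lambda_A)=\oW(O_A)\circ X_A .
\]
Here $X_A$ is the trace of a torsion link, because $H_1(Y_A;\Q)$ injects into the homology of the left side. The Chern numbers of $\fr\cup\s_A$ on the core spheres of $\oW(O_A)$ are independent of $p$. So for large $p$, this part induces an isomorphism $\rho_A$, by Lemma \ref{L2.1}(1). Let $\ft_A$ be the \spinc structure on its domain.

The module $\rho_A(I(X_A)_{\ft_A})$ is the sum of the images of the structures $\s$ on the composite that agree with $\fr\cup\s_A$ on $\oW(O_A)$. By Step 1, only those with $\s|_X=\fr$ contribute. Such an $\s$ differs from $\fr\cup\s_A$ by a cochain on the handles $\Lambda_A$. Its values on $\Lambda_A^1$ vanish, as one sees on the core spheres. Its values on $\Lambda_A^0$ come from a class in $H^1(Z)$. Hence $\s=\fr\cup\s_A$, and
\[
\rho_A\big(I(X_A)_{\ft_A}\big)=u(\im E_{A,\BM}).
\]

\Step{3} The $O_A$ together form an unlink $O\subset Z'$. Add to each $X_A$ the product cobordisms on the lens spaces belonging to the other sublinks, so that all the $X_A$ end at $Z'_O$. By Lemma \ref{L2.1}(1), the last formula persists with one isomorphism $\rho$, induced by $\oW(O)$. Apply Proposition \ref{P4.1} to $Z'_O$ and transport the result by $\rho$. We get a matching for $Z'$ that preserves each $u(\im E_{A,\BM})$, including $\im u$ itself for $A=\BM$. Since $u$ is injective and $H_1/\mathrm{Tors}$ has not changed, it induces the required matching for $Z$.
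\end{proof}

\section{Matching Cubes}\label{Sec5}

Fix positive integers $N$ and $k$, and a ball $B_0\subset S^3$. Let $T\subset B_0$ be a $0$-framed sum of trefoils with $c_T=2k$, with enough summands that Lemma \ref{L2.5}(2) holds for $n=0$, $e=2k$ and $N$. Let $Q$ be the \spinc manifold obtained by surgery on $T$. For a \spinc 3-manifold $Y$ containing $B_0$, put
\[
E_Q(Y)=E(Y\#Q),
\]
and let $q:E(Y)\to E_Q(Y)$ be the map of the trace of $T$. The module $E_Q(Y)$ is finite. By the choice of $T$,
\begin{equation}\label{E5.1}
\ker q\subset U^NF(Y)\quad\text{when }E=F.
\end{equation}

Let $\BL\subset S^3\setminus B_0$ be a decorated link with $2k\mid c_K$ for each null component. A \emph{solution} for $\BL$ is a family of matchings
\[
\Psi_S:F_Q(Y_S)\to G_Q(Y_S),
\]
one for each admissible $S\subset\BL$, which preserve $\im q$ and commute with the maps of all inclusions $S\subset S'$.

\begin{theorem}[The Cube Theorem]\label{T5.1}
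Every such link has a solution.
\end{theorem}
\begin{proof}
After adding a $0$-framed meridian to each non-null component, we may assume that $\BL$ is admissible. For each component $K$, let $J_K$ be the double $\Wh_m$ of a small $0$-framed meridian of $K$. Regard its components as null, with $c=0$. Put
\[
J_S=\bigcup_{K\in S}J_K,\qquad \BM=T\cup\BL\cup J_\BL,\qquad A(S)=T\cup S\cup J_{\BL\setminus S},
\]
where $T$ is also null. In $A(S)$, the link $J_{\BL\setminus S}$ is a split unlink. Let $h:E_Q(Y_S)\to E(Y_{A(S)})$ be the corresponding composite of 1-handle maps, and set
\[
e_S=E_{A(S),\BM}\circ h,\qquad N_S=\im E_{A(S),\BM}.
\]
Let $\fm\subset\A(Y_\BM)$ be the ideal generated by the meridians of $J_\BL$. By Lemma \ref{L2.3}, $e_S$ induces a surjection
\begin{equation}\label{E5.2}
E_Q(Y_S)\to N_S/\fm N_S .
\end{equation}

\Step{1} For $E=F$ and large $m$, the map \eqref{E5.2} is an isomorphism.

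Write $F_{A(S),\BM}=F_{W(J_S)}\circ g$, where $g$ attaches the handles $\BL\setminus S$. The first factor is injective by Lemma \ref{L3.1}, and the meridians of $J_S$ act by zero on its image. So it suffices to show that $gh$ is injective modulo $\fm\im g$.

Follow $g$ by the cobordism that raises the framings of $J_{\BL\setminus S}$ to $1$. This kills their meridians, and hence kills $\fm\im g$. It also ties $T_m$ into each component of $\BL\setminus S$. The decomposition is rigid, since the class of each null component at the middle level survives to one of the two ends. The new handles cancel the 1-handles of $h$. So the resulting map on $F_Q(Y_S)$ is that of $W((\BL\setminus S)^m)$, which is injective by Lemma \ref{L2.6}.

\Step{2} Choose a matching $\Psi$ for $Y_\BM$ by Proposition \ref{P4.2}. It identifies the modules $N_S/\fm N_S$ of the two theories. By \ref{A5}, $F_Q(Y_S)$ and $G_Q(Y_S)$ have the same dimension, so \eqref{E5.2} is an isomorphism for $G$ too. Thus $\Psi$ induces matchings $\Psi_S$. They preserve $\im q$, because $\Psi$ preserves the image belonging to the sublink $A(S)\setminus T$.

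\Step{3} Let $S\subset S'$ be admissible, with map $f:E_Q(Y_S)\to E_Q(Y_{S'})$. Let $\Gamma$ be the product of the meridians of $J_{S'\setminus S}$. By Lemma \ref{L2.3}, applying $\Gamma$ to $h$ replaces the corresponding 1-handles by the 2-handles $J_{S'\setminus S}$. Reordering the handles gives
\[
\Gamma e_S=e_{S'}f .
\]
So $f$ is the map $N_S/\fm N_S\to N_{S'}/\fm N_{S'}$ induced by $\Gamma$, and $\Psi$ commutes with $\Gamma$.
\end{proof}

\part{From Cubes to Functors}

The matchings of Theorem \ref{T5.1} belong to surgery presentations. In this part we remove the dependence on the presentation. The integers $N$ and $k$ stay fixed until Subsection \ref{Subsec7.2}.

\section{Kirby Moves}\label{Sec6}

\subsection{A Universal Link}
A \emph{diagram} is a decorated link $D\subset S^3\setminus B_0$ with nonsingular linking matrix and no null components. Choose a countable family $\K$ of pairwise disjoint decorated knots in $S^3\setminus B_0$ which is $C^\infty$-dense among all decorated knots. Such a family is built inductively from a countable basis of the topology.

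\begin{lemma}\label{L6.1}
There are matchings $\Psi_D$, for all diagrams $D\subset\K$, with the following property. Let $\BL\subset\K$ be finite, and let $O$ be an additional null component with $2k\mid c_O$. Then the $\Psi_D$ with $D\subset\BL$ extend to a solution for $\BL\cup O$.
\end{lemma}
\begin{proof}
Each $\Psi_D$ ranges over a finite set. By compactness, it suffices to treat finitely many pairs $(\BL_i,O_i)$. The condition for $(\BL_i,O_i)$ is unchanged by an isotopy of $O_i$ in the complement of $\BL_i\cup B_0$. After such isotopies, the $O_i$ are disjoint null components of the union of all the $\BL_i\cup O_i$. Apply Theorem \ref{T5.1} to this union.
\end{proof}

Fix such a family. A diffeomorphism $d:Y_D\to Y_{D'}$ will always preserve the \spinc structures and be the identity on $B_0$. We say that $d$ is \emph{respected} if $d_*\Psi_D=\Psi_{D'}d_*$. If $D'\setminus D$ is a $(-1)$-framed unlink in $Y_D\setminus B_0$ with Chern numbers $\pm1$, then the blow-down diffeomorphism is respected, by \ref{A2}.

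We will repeatedly use that a diffeomorphism of a handlebody which is the identity on the boundary is isotopic to the identity relative to the boundary. For the ball this is Cerf's theorem \cite{Ce}, and the general case follows by cutting along disks.

\subsection{Slides}
Let $D=A\cup K$. A framed isotopy in $Y_A\setminus B_0$ from $K$ to a knot $K'$ induces a diffeomorphism of traces. It therefore determines a decoration of $D'=A\cup K'$ and a diffeomorphism $Y_D\to Y_{D'}$. We call this a \emph{slide}. Ordinary handle slides are examples.

\begin{lemma}\label{L6.2}
Slides between diagrams in $\K$ are respected.
\end{lemma}
\begin{proof}
Subdivide the isotopy. Two sufficiently close framed knots have a common push-off, and by density all intermediate knots can be taken in $\K$. Passing through the push-off does not change the isotopy class of the diffeomorphism, since the change takes place in a solid torus. So we may assume that $K$ and $K'$ cobound an annulus in $Y_A$ which induces their framings, and that the isotopy runs along it.

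Fiber a solid torus around the annulus by parallel curves. Let $P\subset\K$ consist of $p$ further fibers, up to a small isotopy, disjoint from the annulus and with framing one less than the fiber framing. In both $Y_D$ and $Y_{D'}$, the link $P$ is a $(-1)$-framed unlink. Take $p$ even, and decorate $P$ so that half of the exceptional spheres have Chern number $1$ and half have $-1$. We obtain maps
\[
E_Q(Y_D)\xrightarrow{\ \cong\ }E_Q(Y_{D\cup P})\xleftarrow{\ f\ }E_Q(Y_{A\cup P})\xrightarrow{\ f'\ }E_Q(Y_{D'\cup P})\xleftarrow{\ \cong\ }E_Q(Y_{D'}).
\]
The outer maps are induced by blow-down diffeomorphisms. The annulus gives a diffeomorphism $d^P:Y_{D\cup P}\to Y_{D'\cup P}$ with $f'=d^P_*f$. Under the blow-downs, $d^P$ corresponds to the given slide, because the two agree outside a solid torus.

Let $K^*\subset Y_D$ be the dual knot of $K$. Blowing down $P$ identifies the cobordism of $f$ with $\oW(K^*+p)$, carrying a steady \spinc structure. For large $p$, the link $A\cup P$ is a diagram, and $f$ is onto by Lemma \ref{L2.4}(2). The matchings commute with $f$ and $f'$, so they commute with $d^P_*$.
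\end{proof}

An isotopy of a whole diagram is a sequence of small slides, so it is respected. We may therefore define $\Psi_D$ for every diagram by moving it into $\K$. Lemmas \ref{L6.1} and \ref{L6.2} then hold with no reference to $\K$.

\subsection{Diffeomorphisms}
For a \spinc 4-manifold $X$ bounded by rational homology spheres, put
\[
\nu(X)=\frac{c_1^2-\sigma(X)}{8}.
\]
Write $\nu(D)$ and $b(D)$ for the values of $\nu$ and $b^+$ on the trace of $D$. Slides preserve both. The class of $\nu(D)$ in $\Q/\Z$ depends only on the \spinc manifold $Y_D$. Let $D^{+n}$ be $D$ together with $n$ split $(+1)$-framed unknots with $c=1$. This changes neither $Y_D$ nor $\nu$.

\begin{proposition}\label{P6.3}
Suppose that $b(D)=b(D')$ and $\nu(D)=\nu(D')$. For all large $n$, a given diffeomorphism $d:Y_D\to Y_{D'}$ is respected as a map from $Y_{D^{+n}}$ to $Y_{D'^{+n}}$.
\end{proposition}
\begin{proof}
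We may freely add split $(-1)$-framed unknots with $c=\pm1$.

\Step{1} We first ignore the decorations.

By Kirby's theorem \cite{Ki}, in the form \cite[Theorem 5.3.6]{GS}, any orientation preserving diffeomorphism is realized up to isotopy by handle slides, after adding split $(\pm1)$-framed unknots to both links. The numbers of positive unknots agree because $b(D)=b(D')$. We can keep the slides away from $B_0$. The diffeomorphism they induce then differs from $d$, up to isotopy relative to $B_0$, by dragging $B_0$ around a framed loop in the link complement. This is induced by a diffeomorphism of $S^3$ fixing $B_0$ and the link. By Cerf's theorem, it is also induced by an isotopy of the link in $S^3\setminus B_0$.

By Lemma \ref{L6.2}, we may now assume that $D$ and $D'$ have the same framed link $L$ and that $d=\Id$. Their decorations induce the same \spinc structure on the boundary. So they differ by twice an integer combination of the columns $M_K$ of the linking matrix.

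\Step{2} Let $H(j)$ be the split union of a $0$-framed Hopf link $x\cup y$ and a $(-1)$-framed unknot $z$, with
\[
c_x=2j,\qquad c_y=2,\qquad c_z=1.
\]
It presents $S^3$, and $\nu(H(j))=j$. The diagram $H(0)$ arises by slides from an unlink $\alpha\cup\beta\cup\gamma$ with framings $1,-1,-1$ and Chern numbers $1,1,-1$; the classes are $x=\alpha-\beta$, $y=\alpha-\gamma$ and $z=\alpha-\beta-\gamma$. So we may add $H(0)$ to both diagrams.

We claim that for each component $K$ and each sign, there are slides
\[
(L,c)\sqcup H(j)\ \rightsquigarrow\ (L,c\mp2M_K)\sqcup H(j')
\]
inducing the identity. Slide $x$ over $\pm K$, and also over $-z$ if the framing of $K$ is odd. Now $x$ has even framing, and $y$ is still its $0$-framed meridian. Slides over $y$ change any crossing involving $x$, and change the framing of $x$ by $\pm2$. Use them to restore the split Hopf link. Each component $K'$ of $L$ is slid over $y$ algebraically $\mp M_{KK'}$ times, which changes $c$ as claimed. If $z$ was used, then $c_z$ becomes $-1$, and we reverse its orientation.

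At every stage, surgery on $x\cup y$ replaces a solid torus around $x$ by a solid torus with the same meridian, and this identifies the 3-manifold with $Y_L$. Under these identifications each move above is an isotopy or is supported in a handlebody of genus at most two. So it induces the identity, which proves the claim.

Repeating the move takes $D\sqcup H(0)$ to $D'\sqcup H(j)$ for some $j$. Since $\nu$ is preserved, $j=0$.
\end{proof}

Let $Y$ be a \spinc rational homology sphere with a chosen ball $B_0$. Adding copies of $H(j)$ to a diagram realizes every value of $\nu$ in the coset of $\Z$ determined by $Y$. Choose a diagram $D$ for $Y$ with $\nu(D)=\nu$, and define
\[
\Psi_Y^{b,\nu}=\Psi_{D^{+n}}:F_Q(Y)\to G_Q(Y),\qquad b=b(D)+n.
\]
By Proposition \ref{P6.3}, two choices give the same map for large $b$. The identities below are likewise understood for large $b$. If $W:Y\to Y'$ is a \spinc trace between rational homology spheres, followed by a diffeomorphism, then
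\begin{equation}\label{E6.1}
\Psi_{Y'}^{b+b^+(W),\,\nu+\nu(W)}\circ F_{W,\s}=G_{W,\s}\circ\Psi_Y^{b,\nu}.
\end{equation}
For a product blown up with Chern number $3$, this reads
\begin{equation}\label{E6.2}
U\Psi_Y^{b,\nu-1}=U\Psi_Y^{b,\nu}.
\end{equation}

\section{Proof of the Main Theorem}\label{Sec7}

\subsection{The Two Parameters}

\begin{proposition}\label{P7.1}
For large $b$, we have $\Psi_Y^{b+1,\nu}=\Psi_Y^{b,\nu}=\Psi_Y^{b,\nu+k}$.
\end{proposition}
\begin{proof}
Let $\bar T_m$ be the mirror of $T_m$, and put $Y_n=Y\#S^3_n(\bar T_m)$. Label the \spinc structure on $S^3_0(\bar T_m)$ with Chern number $2a$ by $a$. Two maps of the exact triangle have components
\[
E_Q(Y_{-1})\xrightarrow{\ \theta_a\ }E_Q(Y_0,a)\xrightarrow{\ w_a\ }E_Q(Y).
\]
By Lemma \ref{L2.6} and duality, we can choose $m$ so that, for $F$, the maps $w_0,\dots,w_{k+1}$ are onto. Let $f_e:E_Q(Y_{-1})\to E_Q(Y)$ be the map of $\oW(\bar T_m-1)$ with Chern number $e$. By \eqref{E2.1}, \ref{A1} and \ref{A2},
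\begin{equation}\label{E7.1}
w_a\theta_a=\sum_{e\text{ odd}}U^{(e^2-1)/8}f_{2a+e}.
\end{equation}
The term indexed by $e$ is the map of a trace with $b^+=1$ and $\nu=a(a+e)/2$, so \eqref{E6.1} applies to it.

We place $\theta_a$ in a cube as follows. Let $D$ be a diagram for $Y$ with parameters $(b,\nu)$. In a separate ball, take a $0$-framed unknot $O$ with $c_O=2a$, and its Seifert push-off $O'$ with framing $-1$. Let $\bar J$ consist of the negatively clasped Whitehead doubles of $m$ meridians of a solid torus containing $O\cup O'$, with framings $-1$. Put $c=1$ on $O'$ and $\bar J$. Blowing down $\bar J$ ties $\bar T_m$ into the solid torus. So $D\cup\bar J\cup O'$ is a diagram for $Y_{-1}$ with parameters $(b,\nu)$. Adding the null component $O$ gives the map $\theta_a$, as one sees by sliding $O$ over $O'$. For $a=0$ and $a=k$, Lemma \ref{L6.1} now provides matchings $\Psi_O$ for $D\cup O$ and $\Psi_a$ for $D\cup\bar J\cup O'\cup O$, compatible with all inclusions.

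\Step{1} Take $a=0$.

For $F$, the map $\theta_0$ is onto. Indeed, given $z_0$, choose $z_1$ with $w_1z_1=w_0z_0$ and apply exactness to $z_0+z_1$. By \eqref{E7.1} and \eqref{E6.1},
\[
\Psi_Y^{b+1,\nu}w_0\theta_0=w_0\theta_0\Psi_{Y_{-1}}^{b,\nu}=w_0\Psi_0\theta_0 .
\]
Hence $\Psi_Y^{b+1,\nu}w_0=w_0\Psi_0$. Precompose with the map that adds $\bar J\cup O'$ to $D\cup O$. The composite with $w_0$ is a blow-up of the trace of a meridian of $O$, so it is the map $\pi$ setting $x=0$. Thus $\Psi_Y^{b+1,\nu}\pi=\pi\Psi_O$. Let $i$ be the map that adds $O$ to $D$. Since $i\pi=x$,
\[
i\,\Psi_Y^{b+1,\nu}\pi=x\Psi_O=\Psi_Ox=i\,\Psi_Y^{b,\nu}\pi .
\]
As $i$ is injective and $\pi$ is onto, the first equality follows. We drop $b$ from the notation.

\Step{2} Take $a=k$, and put $\nu'=\nu+k(k-1)/2$.

Let $v\in F_Q(Y)$. Choose $z_{k-1}$ and $z_{k+1}$ with $w_{k\pm1}z_{k\pm1}=v$. By exactness, $z_{k-1}+z_{k+1}=\sum_a\theta_ay$ for some $y$. Summing \eqref{E7.1} over $a>k$, the sum telescopes modulo $U$ and gives
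\[
v\equiv f_{2k+1}(y)\pmod{UF_Q(Y)}.
\]
Since $\theta_ky=0$, we also have $\theta_k\Psi^\nu_{Y_{-1}}y=0$. Expand the identity
\[
w_k\theta_k\Psi^\nu_{Y_{-1}}y+\Psi_Y^{\nu'}w_k\theta_ky=0
\]
using \eqref{E7.1} and \eqref{E6.1}. The terms with $e=-1$ cancel, and those with $|e|\geq3$ cancel by \eqref{E6.2}. What remains is
\[
(\Psi_Y^{\nu'+k}+\Psi_Y^{\nu'})f_{2k+1}(y)=0 .
\]
By \eqref{E6.2}, the map in parentheses also kills $UF_Q(Y)$. So it kills $v$.
\end{proof}

\subsection{Proof of Theorem \ref{T1.1}}\label{Subsec7.2}
Call a morphism of $\mathbf{Q}$ \emph{elementary} if it is the trace of a link, possibly empty, followed by a diffeomorphism. Fix finitely many objects, finitely many elementary morphisms between them, and an integer $N$. Choose a ball in each object. After isotopies, the links avoid the balls and the diffeomorphisms identify them. The modules $F(Y)/U^N$, with their gradings, $U$-actions and cobordism maps, form a finite-dimensional representation $\bar F$ of a finite quiver, which has a vertex for each object and each degree that occurs. Define $\bar G$ in the same way. The quiver is the same, by \ref{A5} and because cobordism maps have degree $(c_1^2-2\chi-3\sigma)/4$ in both theories.

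\Step{1} For every large $k$, there are degree preserving isomorphisms
\[
\bar\Psi_Y^\nu:F(Y)/U^N\to G(Y)/U^N,
\]
which are $k$-periodic in $\nu$ and satisfy \eqref{E6.1}.

The map $q$ induces a surjection $E(Y)/U^N\to\im q/U^N\im q$, which commutes with elementary morphisms. It is an isomorphism for $F$ by \eqref{E5.1}. Since $\Psi_Y^\nu$ preserves $\im q$, a dimension count using \ref{A5} shows that it is an isomorphism for $G$ too. So $\Psi_Y^\nu$ induces $\bar\Psi_Y^\nu$, which is homogeneous modulo $2k$. If $k$ exceeds the range of degrees that occur, then $\bar\Psi_Y^\nu$ is homogeneous. Its degree is zero by \ref{A5}.

\Step{2} $\bar F\cong\bar G$.

Choose a value $\nu_Y$ of $\nu$ for each object, and give $W:Y\to Y'$ the integer weight $\nu_Y+\nu(W)-\nu_{Y'}$. Extend scalars to an algebraic closure $\bar\F$. For a representation $M$ and $\zeta\in\bar\F^\times$, let $M_\zeta$ be obtained by multiplying each cobordism map by $\zeta$ to the power of its weight. For odd $k$, take the direct sum of the $\bar\Psi^\nu$ over $\nu$ modulo $k$, and diagonalize the cyclic shift on each side. This gives
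\begin{equation}\label{E7.2}
\bigoplus_{\zeta^k=1}\bar F_\zeta\cong\bigoplus_{\zeta^k=1}\bar G_\zeta .
\end{equation}

Let $M$ and $M'$ be indecomposable summands of $\bar F\oplus\bar G$. The set $\{\zeta:M'_\zeta\cong M\}$ is constructible, and it is empty or a coset of a subgroup. So it is finite or all of $\bar\F^\times$. Take $k$ to be a prime so large that none of the finite sets contains a nontrivial $k$-th root of unity. Then $M'_\zeta\cong M$ with $\zeta^k=1$ forces $M'\cong M$. So the multiplicities of $M$ on the two sides of \eqref{E7.2} are its multiplicities in $\bar F$ and $\bar G$, times the same positive integer. By the Krull--Schmidt theorem, $\bar F\cong\bar G$ over $\bar\F$. By the Noether--Deuring theorem, the same holds over $\F$.

\Step{3} As $N$ and the finite collection vary, the isomorphisms $\bar F\cong\bar G$ form a directed inverse system of nonempty finite sets. An element of its limit is a family of degree preserving isomorphisms $\Psi_Y:F(Y)\to G(Y)$ commuting with all elementary morphisms.

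\Step{4} The family $\Psi$ commutes with every morphism $W$ of $\mathbf{Q}$.

Since $b_1(W)=0$, we can write $W=W''\circ W'$, where $W'$ is a rational homology cobordism made of all the 1-handles and equally many 2-handles, and $W''$ has only 2- and 3-handles. The middle level $Y'$ is a rational homology sphere.

Choose a link $L\subset Y'$ whose components run once over the respective 1-handles, and choose $\bn$ by Lemma \ref{L2.4}(1). The new handles cancel the 1-handles, so both $X=W(L-\bn)$ and $X\circ W'$ are elementary. Hence
\[
G_{X,\fr}\big(\Psi F_{W',\s}+G_{W',\s}\Psi\big)=0
\]
for every $\fr$. Since $G_X$ is injective, $\Psi$ commutes with the maps of $W'$. For $W''$, turn the argument upside down: precompose with a cobordism $\oW(L+\bn)$ that cancels the 3-handles and induces a surjection on $F$.

\medskip

The isomorphisms $\Psi_Y$ preserve degree, so they restrict to the uncompleted groups. Finally, $\HF^+(Y)$ and $\fHM_*(Y)$ are the graded duals of $\HF^-(-Y)$ and $\tHM_*(-Y)$, compatibly with cobordism maps; see \cite[Theorem 3.5]{OS06} and \cite[Section 3]{KM}. The inverse transposes of the $\Psi_{-Y}$ give the last assertion. \qed

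\begin{thebibliography}{DLVW}

\bibitem[BS]{BS} J. Baldwin and S. Sivek, \emph{On the equivalence of contact invariants in sutured Floer homology theories}, Geom. Topol. 25 (2021).

\bibitem[Ce]{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem[CG]{CG} D. Cristofaro-Gardiner, \emph{The absolute gradings on embedded contact homology and Seiberg--Witten Floer cohomology}, Algebr. Geom. Topol. 13 (2013).

\bibitem[CGH]{CGH} V. Colin, P. Ghiggini and K. Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology}, parts I--III, Publ. Math. IH\'ES 139 (2024).

\bibitem[DLVW]{DLVW} A. Daemi, T. Lidman, D. S. Vela-Vick and C.-M. M. Wong, \emph{Ribbon homology cobordisms}, Adv. Math. 408 (2022).

\bibitem[GS]{GS} R. Gompf and A. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

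\bibitem[HMZ]{HMZ} K. Hendricks, C. Manolescu and I. Zemke, \emph{A connected sum formula for involutive Heegaard Floer homology}, Selecta Math. 24 (2018).

\bibitem[HR]{HR} Y. Huang and V. G. B. Ramos, \emph{An absolute grading on Heegaard Floer homology by homotopy classes of oriented 2-plane fields}, J. Symplectic Geom. 15 (2017).

\bibitem[Ii]{Ii} N. Iida, \emph{The three-dimensional symplectization question for small Seifert L-spaces and further classes}, arXiv:2609.29534.

\bibitem[Ki]{Ki} R. Kirby, \emph{A calculus for framed links in $S^3$}, Invent. Math. 45 (1978).

\bibitem[KLT]{KLT} \c{C}. Kutluhan, Y.-J. Lee and C. H. Taubes, \emph{HF=HM}, parts I--V, Geom. Topol. 24 (2020). Part V is arXiv:1204.0115.

\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge Univ. Press, 2007.

\bibitem[KMOS]{KMOS} P. Kronheimer, T. Mrowka, P. Ozsv\'ath and Z. Szab\'o, \emph{Monopoles and lens space surgeries}, Ann. of Math. 165 (2007).

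\bibitem[Le]{Le} Y. Lekili, \emph{Heegaard--Floer homology of broken fibrations over the circle}, Adv. Math. 244 (2013).

\bibitem[Lin]{Lin} F. Lin, \emph{Pin(2)-monopole Floer homology, higher compositions and connected sums}, J. Topol. 10 (2017).

\bibitem[MO]{MO} C. Manolescu and P. Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries on links}, arXiv:1011.1317.

\bibitem[OS03]{OS03} P. Ozsv\'ath and Z. Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003).

\bibitem[OS04a]{OS04a} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem[OS04b]{OS04b} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem[OS05]{OS05} P. Ozsv\'ath and Z. Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. 194 (2005).

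\bibitem[OS06]{OS06} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. 202 (2006).

\bibitem[OS08]{OS08} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. 8 (2008).

\bibitem[Ra]{Ra} V. G. B. Ramos, \emph{Absolute gradings on ECH and Heegaard Floer homology}, Quantum Topol. 9 (2018).

\bibitem[Ta]{Ta} C. H. Taubes, \emph{Embedded contact homology and Seiberg--Witten Floer cohomology}, parts I--V, Geom. Topol. 14 (2010).

\bibitem[Wa]{Wa} D. Wang, \emph{Monopoles and Landau--Ginzburg models III: a gluing theorem}, arXiv:2010.04318.

\bibitem[Wall]{Wall} C. T. C. Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. 39 (1964).

\bibitem[Wu]{Wu} B. J. Wuebben, \emph{Cobordism maps and Atiyah--Floer isomorphisms for framed instanton homology I}, arXiv:2611.10002.

\bibitem[Ze]{Ze} I. Zemke, \emph{Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.

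\end{thebibliography}

\end{document}
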